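# The irregularity and the degree of a Galois covering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the irregularity of the finite étale Galois coverings of a smooth complex variety of dimension $n$. Apart from the contributions of finitely many fibrations, it is at most a constant times the $n$-th root of the degree. The exponent is optimal. It is the one predicted by Sarnak and Xue for arithmetic ball quotients, but no arithmetic assumption is needed. We deduce their bound on the first Betti number for non-arithmetic lattices, and a bound with exponent $1/(3g-3)$ for all normal subgroups of finite index in the mapping class group.

---

Let $U$ be a smooth complex variety of dimension $n\ge 1$ and $V\to U$ be a connected finite étale Galois covering of degree $N$. Let $q(V)$ denote the dimension of the Albanese variety of a smooth projective model of $V$. If $U$ is projective, we have $b_1(V)=2q(V)$. We study how fast $q(V)$ can grow with $N$ when $U$ is fixed.

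The trivial bound is linear in $N$. In a tower exhausting the fundamental group of a projective variety, the ratio $b_1(V)/N$ tends to the $L^2$-Betti number by Lück [Lü]. By Gromov [Gr], [ABR], this limit vanishes unless the group comes from a curve. These results give no rate. For principal congruence coverings of compact arithmetic quotients of the complex $n$-ball, a conjecture of Sarnak and Xue [SX] predicts $b_1(V)=O(N^{1/n+\varepsilon})$, and they obtained the exponent $7/12$ for $n=2$. For such coverings attached to unitary groups, endoscopy gives bounds even stronger than the prediction [Ma], [MS]. Outside the arithmetic setting, there are estimates in terms of the injectivity radius under curvature assumptions [Ye], [DS]. Abelian coverings are governed by cohomology jump loci; see [Li], [DL].

We prove that the exponent $1/n$ holds for every variety and all its Galois coverings, and that fibrations are the only obstruction. For a fibration $f\colon U\dashrightarrow Z$, put $m(f)=\dim Z$. Let $N_f(V)$ be the number of components of the inverse image in $V$ of a general fiber. For the identity, these numbers are $n$ and $N$. The main result, Theorem 4.2.3, states that there are a finite set $\mathfrak F$ of non-constant fibrations and a constant $c$, both depending only on $U$, such that
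$$q(V)\le c\sum_{f\in\mathfrak F}N_f(V)^{1/m(f)} .$$
It also states that $q(V)$ is the genus of a curve dominated by $V$, up to an error $O(N^{1/2})$. The exponent $1/n$ cannot be lowered and the Galois assumption cannot be dropped.

We give two applications. The first is the bound $b_1=O(N^{1/n})$ for the normal congruence subgroups of an arbitrary cocompact lattice of $SU(n,1)$, $n\ge2$, arithmetic or not. The second concerns the mapping class group ${\rm Mod}_g$ for $g\ge3$. Ivanov [Iv] asked whether $b_1(\Gamma)=0$ for every subgroup $\Gamma$ of finite index. This is known for special classes of subgroups, for instance those containing the Torelli group [Ha]; see also [Pu], [EH]. We prove
$$b_1(\Gamma)\le c_g\,[{\rm Mod}_g:\Gamma]^{1/(3g-3)}$$
for every normal subgroup of finite index. To our knowledge, no power saving was known in this generality. We do not prove the vanishing. Also, for an open variety in general, we bound only the part $2q(V)$ of $b_1(V)$.

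The proof rests on an inequality between the irregularity of a variety $Y$ and the multiplicities of divisors at one point. We twist an ample line bundle by a Poincaré bundle on the product of $Y$ with a curve in $Y$, and expand its sections along the diagonal. The twist lowers the slope of the bundle of sections quadratically and that of the bundle of jets linearly. Both changes are proportional to the irregularity. The comparison of sections with jets is the slope method of Bost [Bo], and twists by Poincaré bundles are familiar from diophantine approximation [Fa].

If the multiplicities are too large for this inequality to be useful, we pass to a subvariety. For this step we use the differentiation method of Ein, Küchle and Lazarsfeld [EKL]. The idea that it produces fibrations is due to Nakamaye [Na] and to Hwang and Keum [HK].

Section 1 collects facts on linear systems and adjunction. The basic inequality is proved in Section 2. In Section 3, we attach to a polarized variety a canonical abelian subvariety of small dimension. Section 4 contains the proof of the main theorem. The applications and the examples showing optimality are in Section 5.

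## Notation

Varieties are integral and defined over $\mathbb C$. The irregularity $q$ of a variety, or of its function field, is that of a smooth projective model. A *Galois covering* of a smooth variety means a connected finite étale Galois covering.

A *fibration* of $U$ is a dominant rational map $f\colon U\dashrightarrow Z$ such that $\mathbb C(Z)$ is algebraically closed in $\mathbb C(U)$. Two fibrations are identified if they define the same subfield. For a covering $V\to U$, we write $V_f$ for the algebraic closure of $\mathbb C(Z)$ in $\mathbb C(V)$. Thus $N_f(V)=[V_f:\mathbb C(Z)]$.

Suppose that $Y$ is defined over a countable algebraically closed subfield $k_0\subset\mathbb C$. A point of $Y(\mathbb C)$ is *generic over $k_0$* if it lies in no proper closed subset defined over $k_0$. Any two such points are conjugate under ${\rm Aut}(\mathbb C/k_0)$. If an abelian variety is defined over $k_0$, so are all its abelian subvarieties.

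## 1. Preliminaries on linear systems

### 1.1. Review on multiplicities

Let $Y$ be a normal projective variety of dimension $n$, $y\in Y$ be a smooth point and $L$ be a big $\mathbb Q$-Cartier divisor. We put
$$\tau(L;y)=\sup\{{\rm mult}_y\,\Theta\mid \Theta\ge0,\ \Theta\sim_{\mathbb Q}L\}.$$
Let $\sigma$ be the blow-up at $y$, with exceptional divisor $E$. Since $L$ is big, $\tau(L;y)$ is also the largest $t$ such that $\sigma^*L-tE$ is pseudo-effective. The pseudo-effective cone is closed. Hence, for an ample divisor $H$, we have
$$\limsup_{\varepsilon\to0^+}\tau(L+\varepsilon H;y)\le\tau(L;y).\tag{1.1}$$

**Lemma 1.1.1.** *Let $L$ be an ample line bundle on $Y$ and $R\subset H^0(Y,L^{k})$ be a non-zero subspace. Let $F$ be an irreducible component of the base locus of $R$, of dimension $d$, meeting the smooth locus of $Y$. Assume that every section in $R$ vanishes to order at least $m\ge1$ along $F$.*

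1. *We have $m^{n-d}(L^d\cdot F)\le k^{n-d}(L^n)$.*
2. *There is an effective $\mathbb Q$-divisor $\Theta\sim_{\mathbb Q}\lambda L$ with $\lambda\le nk/m$ such that $(Y,\Theta)$ is log canonical at the generic point of $F$ and has $F$ as a log canonical center.*

*Proof.* 1. We construct effective cycles $\Gamma_i$ of codimension $i$, for $0\le i\le n-d$, all of whose components contain $F$, such that
$$(L^{n-i}\cdot\Gamma_i)\le k^i(L^n),\qquad {\rm mult}_F\,\Gamma_i\ge m^i .$$
We start with $\Gamma_0=Y$. For $i<n-d$, no component of $\Gamma_i$ lies in the base locus, since it contains $F$ strictly. We intersect $\Gamma_i$ with a general member of $R$ and discard the components not containing $F$. The degree bound is preserved because $L$ is ample. The multiplicity bound follows from [Fu, §12.4]. The last cycle is a multiple of $F$, and the assertion follows.

2. The local ring of $Y$ along $F$ is regular of dimension $n-d$. In it, the base ideal $\mathfrak b$ is primary to the maximal ideal $\mathfrak m$ and is contained in $\mathfrak m^m$. Its log canonical threshold $t$ is therefore a rational number at most $(n-d)/m$.

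Take general members $D_1,\dots,D_r$ of $R$ with $r>t$, and put $\Theta=(t/r)\sum D_i$. On a log resolution of $\mathfrak b$, the moving parts of the $D_i$ are smooth and transversal by Bertini's theorem, and they have coefficient $t/r<1$. Thus $\Theta$ has the required properties, with $\lambda=tk$. ∎

### 1.2. Review on adjunction

**Definition 1.2.1.** Let $a\ge0$ be a rational number. A *polarized variety of type $a$* is a pair $(Y,L)$, where $Y$ is a normal projective variety of positive dimension and $L$ is an ample line bundle, with the following property. There is an effective $\mathbb Q$-divisor $\Delta$ such that $K_Y+\Delta$ is $\mathbb Q$-Cartier and $aL-(K_Y+\Delta)$ is nef.

**Lemma 1.2.2.** *Let $X$ be a normal projective $\mathbb Q$-factorial variety, $D$ be a reduced divisor and $H$ be an ample line bundle. There is a number $a$ with the following property. If $Y$ is normal and $\pi\colon Y\to X$ is finite, surjective and unramified in codimension one outside $D$, then $(Y,\pi^*H)$ is of type $a$.*

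*Proof.* Choose $a\ge0$ such that $aH-(K_X+D)$ is nef. For $\Delta=(\pi^{-1}D)_{\rm red}$, the ramification formula gives $K_Y+\Delta=\pi^*(K_X+D)$. ∎

We use the following form of Kawamata's subadjunction [Ka].

**Theorem 1.2.3** ([FH, Theorem 1.1]). *Let $Y$ be a normal projective variety and $\Delta$ be an effective $\mathbb Q$-divisor such that $K_Y+\Delta$ is $\mathbb Q$-Cartier. Let $F$ be a log canonical center; the pair is required to be log canonical only at the generic point of $F$. Let $\nu\colon F^\nu\to Y$ be the map from the normalization of $F$. Then*
$$\nu^*(K_Y+\Delta)\sim_{\mathbb Q}K_{F^\nu}+\Delta_1+M,$$
*where $\Delta_1$ is an effective $\mathbb Q$-divisor and $M$ is the push-forward of a nef $\mathbb Q$-divisor on a projective birational model of $F^\nu$.*

**Corollary 1.2.4.** *In the situation of Lemma 1.1.1, assume that $d\ge1$ and $m\ge k$. Assume also that $(Y,L)$ is of type $a$, with a divisor $\Delta$ whose support does not contain $F$. Then $(F^\nu,\nu^*L)$ is of type $a+n+1$.*

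*Proof.* We apply Theorem 1.2.3 to $\Delta+\Theta$, where $\Theta\sim_{\mathbb Q}\lambda L$ with $\lambda\le n$ is given by Lemma 1.1.1.2. The divisor $M+\nu^*L$ is the push-forward of a big divisor, so it is $\mathbb Q$-linearly equivalent to an effective one. Hence there is an effective $\Delta_F$ such that
$$K_{F^\nu}+\Delta_F\sim_{\mathbb Q}\nu^*(K_Y+\Delta+(\lambda+1)L).$$
The assertion follows. ∎

## 2. Irregularity and multiplicity

### 2.1. The Poincaré class

Let $Y$ be a smooth projective variety of dimension $n\ge1$ and irregularity $q$. Let $L$ be a very ample line bundle. Let $C\subset Y$ be a smooth connected curve which is a complete intersection of $n-1$ members of $|L|$. We write $\gamma\colon C\to Y\times C$ for the diagonal map, and we denote ${\rm pr}_1^*L$ also by $L$.

**Lemma 2.1.1.** *There is a class $u\in H^1(Y,\mathbb Q)\otimes H^1(C,\mathbb Q)\subset H^2(Y\times C,\mathbb Q)$ of Hodge type $(1,1)$ such that*
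$$\deg\gamma^*u=2q,\qquad (u\cdot L^n)=0,\qquad (u^2\cdot L^{n-1})=-2q,\qquad u^3=0 .$$

*Proof.* The alternating form $\psi(a,b)=\int_Y a\,b\,L^{n-1}=\int_C a\,b$ polarizes the Hodge structure $H^1(Y,\mathbb Q)$. Take a symplectic basis $a_1,\dots,a_q,b_1,\dots,b_q$ with $\psi(a_i,b_j)=\delta_{ij}$, and put
$$u=\sum_i\bigl(a_i\otimes b_i|_C-b_i\otimes a_i|_C\bigr).$$
This is the image of the tensor inverse to $\psi$, up to sign, so it is of type $(1,1)$.

The first equality is clear. The second and the fourth hold for degree reasons. For the third, we use the rule $(a\otimes b)(a'\otimes b')=-aa'\otimes bb'$. For each $i$, the two cross terms contribute $\psi(a_i,b_i)\psi(b_i,a_i)=-1$ each. All other terms contribute $0$. ∎

### 2.2. Jets along the diagonal

**Theorem 2.2.1.** *Let $Y$ be a smooth projective variety of dimension $n\ge1$ whose Albanese map is generically finite onto its image. Let $L$ be a nef and big $\mathbb Q$-divisor and $y\in Y$ be any point. Then*
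$$q(Y)\le n+n\,\frac{(K_Y\cdot L^{n-1})}{(L^n)}\,\tau(L;y).$$

*Proof.* By (1.1), we may assume that $L$ is ample. The inequality is invariant under scaling, so we may assume that $L$ is the square of a very ample line bundle.

By assumption, $\Omega^1_Y$ is generated by global sections on a dense open subset. By Bertini's theorem, there is a curve $C$ as in §2.1 that contains $y$ and meets this open subset. We put
$$q=q(Y),\qquad v=(L^n)=(L\cdot C),\qquad \kappa=(K_Y\cdot C),\qquad \tau=\tau(L;y).$$
For a vector bundle on $C$, let $\mu$ denote the slope, that is, the degree divided by the rank. Every quotient bundle of $\Omega^1_Y|_C$ has non-negative degree. Hence $\kappa\ge0$, and every subbundle of $\Omega^1_Y|_C$ has slope at most $\kappa$. In characteristic zero, tensor products of semistable bundles are semistable. Therefore every non-zero subsheaf of ${\rm Sym}^j\Omega^1_Y|_C$ has slope at most $j\kappa$.

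By the Lefschetz theorem on $(1,1)$-classes, there are an integer $e\ge1$ and a line bundle $\mathcal M$ on $Y\times C$ such that
$$c_1(\mathcal M)=e\Bigl(L-\frac vn\,u\Bigr)$$
in rational cohomology. After twisting by a numerically trivial line bundle pulled back from $Y$, we may assume $\mathcal M|_{Y\times\{y\}}\simeq L^e$. Lemma 2.1.1 gives
$$(\mathcal M^{n+1})=-e^{n+1}(n+1)\frac{qv^2}{n},\qquad \deg\gamma^*\mathcal M=e\Bigl(v-\frac{2qv}{n}\Bigr).\tag{2.1}$$

The line bundle $\mathcal M$ is ample relative to ${\rm pr}_2$. For large $k$, the higher direct images of $\mathcal M^k$ vanish. Then $\mathcal W_k={\rm pr}_{2*}\mathcal M^k$ is a vector bundle on $C$ whose fiber at $y$ is $H^0(Y,L^{ek})$. Its rank is $v(ek)^n/n!+O(k^{n-1})$. By the Riemann–Roch theorem, its degree is
$$\chi(Y\times C,\mathcal M^k)-{\rm rank}\,\mathcal W_k\cdot\chi(\mathcal O_C)=\frac{(\mathcal M^{n+1})}{(n+1)!}k^{n+1}+O(k^n).$$
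Thus we obtain
$$\mu(\mathcal W_k)=-ek\,\frac{qv}{n}+O(1).\tag{2.2}$$

Let $\mathcal I$ be the ideal of $\gamma(C)$ and put $m=\lfloor ek\tau\rfloor$. We consider the map
$$\mathcal W_k\longrightarrow\mathcal J_k={\rm pr}_{2*}(\mathcal M^k/\mathcal I^{m+1}\mathcal M^k).$$
On the fiber at $y$, it sends a section of $L^{ek}$ to its $m$-jet at $y$. This is injective by the definition of $\tau$. Hence $\mathcal W_k$ is a subsheaf of $\mathcal J_k$.

The conormal bundle of $\gamma(C)$ is $\Omega^1_Y|_C$. So $\mathcal J_k$ is a successive extension of the bundles ${\rm Sym}^j\Omega^1_Y|_C\otimes\gamma^*\mathcal M^k$ for $0\le j\le m$. By (2.1), it follows that
$$\mu(\mathcal W_k)\le m\kappa+ek\Bigl(v-\frac{2qv}{n}\Bigr).\tag{2.3}$$
We compare (2.2) and (2.3), divide by $ek$ and let $k\to\infty$. This gives $qv/n\le v+\kappa\tau$, as required. ∎

## 3. An abelian subvariety attached to a polarization

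### 3.1. Base loci at a generic point

Let $Y$ be a normal projective variety of dimension $n$ and $L$ be an ample line bundle. We assume that they are defined over a countable algebraically closed subfield $k_0\subset \mathbb C$. We fix an integer $k\ge1$. For a smooth point $y$, let $R_m(y)\subset H^0(Y,L^k)$ be the space of sections vanishing to order at least $m$ at $y$. Let ${\rm Bs}_m(y)$ be its base locus. These closed subsets increase with $m$.

**Lemma 3.1.1** (cf. [EKL, §2]). *Let $y\in Y$ be generic over $k_0$, and let $k_1\subset\mathbb C$ be the algebraic closure of $k_0(y)$. Let $m\ge 1$, and let $F$ be an irreducible component of ${\rm Bs}_m(y)$ containing $y$. Let $x\in F$ be generic over $k_1$. Then $x$ is a generic point of $Y$ over $k_0$, and*
$$R_{2m}(y)\subset R_m(x).$$

*Proof.* Let $T\subset Y\times Y$ be the smallest closed subset defined over $k_0$ that contains $(x,y)$. It is irreducible and contains $F\times\{y\}$. Hence it contains $(y,y)$, and therefore the diagonal. Thus ${\rm pr}_1\colon T\to Y$ is dominant and $x$ is generic over $k_0$. By generic smoothness, $T$ is smooth at $(x,y)$ and ${\rm pr}_1|_T$ is a submersion there.

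The space $R_{2m}(y)$ is defined over $k_0(y)$. It is therefore spanned by the values at $y$ of sections $s$ of ${\rm pr}_1^*L^k$ on $Y\times Y^\circ$ that vanish to order $2m$ along the diagonal. Here $Y^\circ$ is a small smooth open subset, and $Y^\circ$ and $s$ are defined over $k_0$.

Choose étale coordinates on $Y^\circ$ over $k_0$. A derivative of $s$ of order at most $m$ in these coordinates vanishes to order at least $m$ along the diagonal. Its value at $y$ lies in $R_m(y)$, so it vanishes at $(x,y)$. Being defined over $k_0$, it vanishes on $T$.

Since ${\rm pr}_1|_T$ is a submersion at $(x,y)$, we can split the coordinates on the second factor into two groups $(z',z'')$ so that $T$ is locally an analytic graph $z''=h(w,z')$. Here $w$ is the variable in the first factor. Taylor expansion in $z''-h(w,z')$ shows that $s$ vanishes to order at least $m$ along $T$ near $(x,y)$. Hence its value at $y$ belongs to $R_m(x)$. ∎

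Now let $\delta$ be a positive rational number with $\delta^n>(L^n)$. In particular, we have $\delta>1$. Assume that
$$\tau(L;y)>2^{n-1}\delta\tag{3.1}$$
for one, and hence for every, point $y$ generic over $k_0$. Let $k$ be the least positive integer such that $k\delta$ is an integer and $R_{2^{n-1}k\delta}(y)\ne0$. We put $m_j=2^jk\delta$ and let $d_j$ be the dimension of ${\rm Bs}_{m_j}(y)$ at $y$. These numbers depend neither on the generic point $y$ nor on $k_0$.

**Proposition 3.1.2.** *There is an integer $j$ with $0\le j\le n-2$ and $d_j=d_{j+1}$. Take the least one, and put $m=m_j$ and $d=d_j$. Then $1\le d\le n-1$, and the following hold.*

1. *There is exactly one irreducible component $F(y)$ of ${\rm Bs}_m(y)$ containing $y$.*
2. *We have $(L^d\cdot F(y))<\delta^d$.*
3. *If $(Y,L)$ is of type $a$, with $\Delta$ defined over $k_0$, then the normalization of $F(y)$, polarized by $L$, is of type $a+n+1$.*

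*Proof.* If $d_0=0$, Lemma 1.1.1.1 applied to $F=\{y\}$ gives $\delta^n\le(L^n)$, a contradiction. We also have $d_{n-1}\le n-1$ by the choice of $k$. Thus
$$1\le d_0\le\dots\le d_{n-1}\le n-1,$$
and $j$ exists.

Let $F$ be a component of ${\rm Bs}_m(y)$ of dimension $d$ containing $y$. Since $d_j=d_{j+1}$, it is also a component of ${\rm Bs}_{2m}(y)$. Take $x\in F$ as in Lemma 3.1.1.

1. By that lemma, we have ${\rm Bs}_m(x)\subset{\rm Bs}_{2m}(y)$. The only component of ${\rm Bs}_{2m}(y)$ containing $x$ is $F$. So every component of ${\rm Bs}_m(x)$ containing $x$ lies in $F$. One of them has dimension $d$, because $x$ is generic over $k_0$. That component is equal to $F$, and it is therefore the only one. Since $x$ and $y$ are conjugate over $k_0$, the assertion follows.

2 and 3. By Lemma 3.1.1, the sections in $R_{2m}(y)$ vanish to order at least $m$ along $F$. We have $m\ge k\delta>k$. Lemma 1.1.1.1 gives
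$$\delta^{n-d}(L^d\cdot F)\le(L^n)<\delta^n .$$
Since $y$ is not in the support of $\Delta$, Corollary 1.2.4 gives 3. ∎

### 3.2. Construction of the abelian subvariety

We fix a rational number $\delta>1$ and consider triples $(Y,L,\alpha)$ of the following kind:

- $Y$ is a normal projective variety of dimension $n\ge1$;
- $L$ is an ample line bundle with $(L^n)<\delta^n$;
- $\alpha\colon Y\dashrightarrow A$ is a rational map to an abelian variety, taken up to translation.

We put $c(n,a)=2^nn(a+2n^2)$.

**Theorem 3.2.1.** *One can attach to every such triple an abelian subvariety $B=B(Y,L,\alpha)$ of $A$ so that the following hold.*

1. *The construction is compatible with isomorphisms of triples and with conjugation by automorphisms of the field $\mathbb C$.*
2. *The general fibers of $Y\dashrightarrow A/B$ have positive dimension.*
3. *If $(Y,L)$ is of type $a$, then $\dim B\le c(n,a)\,\delta$.*

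*Proof.* We proceed by induction on $n$. Choose a countable algebraically closed field of definition $k_0$ of the triple, and a point $y\in Y$ generic over $k_0$. We distinguish three cases. Which one occurs is independent of these choices.

First, suppose that $\alpha$ is not generically finite onto its image. We put $B=0$, and there is nothing to prove.

Second, suppose that $\alpha$ is generically finite onto its image and that $\tau(L;y)\le2^{n-1}\delta$. We define $B$ to be the abelian subvariety generated by the differences of points of the image of $\alpha$. Properties 1 and 2 are clear.

For 3, take a resolution $\widetilde Y\to Y$ which is an isomorphism over the smooth locus. Since $\Delta$ is effective, we have
$$(K_{\widetilde Y}\cdot L^{n-1})=(K_Y\cdot L^{n-1})\le a(L^n).$$
By Theorem 2.2.1, we obtain
$$\dim B\le q(\widetilde Y)\le n+2^{n-1}na\delta\le c(n,a)\delta .$$

Third, suppose that $\alpha$ is generically finite onto its image and that (3.1) holds. This does not occur for $n=1$. Let $\nu\colon F(y)^\nu\to Y$ be the normalization of the subvariety of Proposition 3.1.2. The map $\alpha$ is defined at $y$. By Proposition 3.1.2.2 and the induction hypothesis, we may put
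$$B=B(F(y)^\nu,\nu^*L,\alpha\circ\nu).$$

We check that $B$ is independent of the choices. Another generic point has the form $\sigma(y)$ with $\sigma\in{\rm Aut}(\mathbb C/k_0)$. By Proposition 3.1.2.1, we have $F(\sigma(y))=\sigma(F(y))$. By the induction hypothesis, the point $\sigma(y)$ gives the abelian subvariety $\sigma(B)$. This equals $B$, since $B$ is defined over $k_0$. By enlarging $k_0$, we see that $B$ is also independent of $k_0$. Property 1 now follows from the induction hypothesis.

Suppose that $Y\dashrightarrow A/B$ were generically finite onto its image. It is defined over $k_0$, so it would be quasi-finite near $y$. Its restriction to $F(y)$ would then be generically finite, contrary to the induction hypothesis. This proves 2.

For 3, we enlarge $k_0$ so that $\Delta$ is defined over it. By Proposition 3.1.2.3, we have $\dim B\le c(d,a+n+1)\delta$. Since $n+1+2d^2\le2n^2$ for $d<n$, this is at most $c(n,a)\delta$. ∎

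**Corollary 3.2.2.** *Let $X$ be a normal projective $\mathbb Q$-factorial variety of dimension $n\ge1$ and $D$ be a reduced divisor. There is a constant $c$ with the following property.*

*Let $\pi\colon Y\to X$ be as in Lemma 1.2.2, of degree $N$, and let $\alpha\colon Y\dashrightarrow A$ be the Albanese map of a smooth projective model. Then there is an abelian subvariety $B\subset A$, stable under ${\rm Aut}(Y/X)$, such that $\dim B\le cN^{1/n}$ and the general fibers of $Y\dashrightarrow A/B$ have positive dimension.*

*Proof.* Fix an ample line bundle $H$ on $X$ and put $L=\pi^*H$. Then $(L^n)=N(H^n)$. We apply Theorem 3.2.1 with a rational number $\delta$ satisfying $(L^n)^{1/n}<\delta\le2(L^n)^{1/n}$. The bound follows from Lemma 1.2.2. An automorphism of $Y$ over $X$ induces an automorphism of the triple $(Y,L,\alpha)$, and so it preserves $B$. ∎

## 4. Irregularity of a Galois covering

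In this section, $X$ denotes a smooth projective variety of dimension $n\ge1$, $D$ a divisor with simple normal crossings, and $U=X\setminus D$. For a Galois covering $V\to U$ with group $G$, we write $\pi\colon Y\to X$ for the normalization of $X$ in $V$.

By Abhyankar's lemma, $Y$ has quotient singularities. Every rational map from such a variety to an abelian variety is a morphism. Indeed, it extends on the smooth local charts, and the extensions descend to the quotients.

### 4.1. Finiteness of fibrations

**Definition 4.1.1.** A fibration $f$ of $X$ with $0<m(f)<n$ is *admissible* if it arises in the following way. There are a Galois covering $V\to U$ with group $G$, and a $G$-equivariant surjective morphism $\varphi\colon Y\to W$ with connected fibers. The variety $W$ is normal and projective, and its smooth models are of general type. The fibration $f$ is the induced morphism $X\to W/G$.

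The next proof uses the sheaf of forms attached to a fibration, as in the theory of Bogomolov sheaves [Ca].

**Proposition 4.1.2.** *There are only finitely many admissible fibrations.*

*Proof.* Let $f$ be admissible and put $m=m(f)$. Let $\mathcal L_f\subset\Omega^m_X(\log D)$ be the saturated subsheaf of rank one that is generically generated by the pull-backs of $m$-forms on $W/G$. It is reflexive, hence invertible, and it is a subbundle outside codimension two. Outside codimension two on $Y$, we have
$$\pi^*\Omega^m_X(\log D)=\Omega^m_Y(\log\,(\pi^{-1}D)_{\rm red}).$$

We claim that there is a dense open subset $X_f\subset X$ such that, for every irreducible curve $\Gamma$ meeting $X_f$,
$$(\mathcal L_f\cdot\Gamma)=0\quad\Longleftrightarrow\quad f(\Gamma)\text{ is a point}.\tag{4.1}$$

Let $\widetilde W$ be a resolution of $W$. The pull-back of a section of $rK_{\widetilde W}$ is a regular tensor in codimension one on $Y$. By saturation and normality, it is a section of $\pi^*\mathcal L_f^{\,r}$. For a suitable $r$, the ratios of these sections generate $\mathbb C(W)$. Hence $\mathcal L_f$ is pseudo-effective. Moreover, $\pi^*\mathcal L_f$ has positive degree on every curve that meets a suitable dense open subset of $Y$ and is not contracted by $\varphi$.

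Next, let $\omega$ be a non-zero rational $m$-form on $W$, and regard $\varphi^*\omega$ as a rational section of $\pi^*\mathcal L_f$. Let $P\subset Y$ be a prime divisor dominating $W$. The form $\varphi^*\omega$ is regular along $P$, and its restriction to $P$ is a non-zero $m$-form. It is therefore non-zero modulo the ideal of $P$, both in $\Omega^m_Y$ and in $\Omega^m_Y(\log P)$. Thus $P$ does not occur in the divisor of this section. Since $\varphi$ is a proper morphism, the divisor of the section is disjoint from the general fiber. So $\pi^*\mathcal L_f$ is trivial on the general fiber of $\varphi$. This proves (4.1).

Any two points of an irreducible projective variety lie on an irreducible curve. Hence, by (4.1), two admissible fibrations whose sheaves $\mathcal L_f$ are numerically equivalent have the same general fibers. They are then equal.

Finally, fix an ample line bundle $H$ and an injection $\Omega^m_X(\log D)\to H^{\oplus b}$. Then $H\otimes\mathcal L_f^{-1}$ has a non-zero section. The pseudo-effective cone is closed and contains no line. So the classes $\xi\in N^1(X)_{\mathbb R}$ such that both $\xi$ and $H-\xi$ are pseudo-effective form a compact set. This set contains only finitely many integral classes, and the assertion follows. ∎

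### 4.2. The main theorem

**Lemma 4.2.1.** *Let $f$ be a fibration of $U$. There is a smooth quasi-projective model $Z$ of its base with the following property. For every Galois covering $V\to U$, the normalization $Z'$ of $Z$ in $V_f$ is a Galois covering of $Z$.*

*Proof.* Choose $Z$ and a dense open subset $U'\subset U$ such that $f\colon U'\to Z$ is smooth and surjective. Let $V'\subset V$ be the inverse image of $U'$.

The Galois group $G$ preserves $V_f$. Its fixed field is $V_f\cap\mathbb C(U)=\mathbb C(Z)$. Hence $G$ acts transitively on the fibers of $Z'\to Z$, and the equivariant morphism $V'\to Z'$ is surjective. Since $V'\to Z$ is smooth, the map $Z'\to Z$ is unramified in codimension one. It is étale by purity of the branch locus. ∎

**Proposition 4.2.2.** *There is a constant $c$ with the following property. For every Galois covering $V\to U$ of degree $N$, there is a fibration $f$, either constant or admissible, such that*
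$$q(V)\le q(V_f)+cN^{1/n}.$$

*Proof.* Let $\alpha\colon Y\to A$ be the Albanese morphism, and take $B\subset A$ as in Corollary 3.2.2. The group $G$ acts on $A/B$ by affine automorphisms, and it preserves the image $S$ of $Y$. We have $\dim S<n$.

Let $B'/B$ be the identity component of the group of translations preserving $S$. Then $B'$ is $G$-stable and $\dim B'\le\dim B+n$. By Ueno's theorem [Ue, Theorem 10.9], the image $S'$ of $Y$ in $A/B'$ is either a point or of general type.

If $S'$ is a point, we have $A=B'$, and we take $f$ to be constant. Otherwise, let $Y\to W\to S'$ be the Stein factorization. The variety $W$ is of general type, and it defines an admissible fibration $f$ with $V_f=\mathbb C(W)$. The image of $W$ generates $A/B'$, so $\dim A/B'\le q(V_f)$.

In both cases, we obtain $q(V)\le q(V_f)+\dim B+n$. ∎

We can now prove the result announced in the introduction.

**Theorem 4.2.3.** *Let $U$ be any smooth complex variety of dimension $n\ge1$. There are a finite set $\mathfrak F$ of non-constant fibrations of $U$, containing the identity, and a constant $c$, such that the following hold for every Galois covering $V\to U$ of degree $N$.*

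1. *We have*
$$q(V)\le c\sum_{f\in\mathfrak F}N_f(V)^{1/m(f)}.$$
2. *Let $g(V)$ be the largest genus of the fields $V_f$ for $f\in\mathfrak F$ with $m(f)=1$. Put $g(V)=0$ if there is no such $f$. Then*
$$g(V)\le q(V)\le g(V)+cN^{1/2}.$$

*Proof.* Shrinking $U$ is harmless. So we may assume that $U=X\setminus D$ as above. We use induction on $n$. For $n=1$, we take $\mathfrak F=\{{\rm id}\}$. Then 1 follows from Proposition 4.2.2, and 2 is trivial.

Assume $n\ge2$. By Proposition 4.1.2, there are finitely many admissible fibrations $f$. For each of them, choose a model $Z$ as in Lemma 4.2.1. The induction hypothesis gives a finite set $\mathfrak F_Z$ of fibrations of $Z$. Let $\mathfrak F$ consist of the identity and of all the compositions $h\circ f$ with $f$ admissible and $h\in\mathfrak F_Z$.

Given $V$, take $f$ as in Proposition 4.2.2. If $f$ is constant, both upper bounds are clear. Otherwise, let $Z'\to Z$ be the Galois covering with function field $V_f$. Its degree is at most $N$. Since $V_f$ is algebraically closed in $\mathbb C(V)$, we have $Z'_h=V_{h\circ f}$ for every $h\in\mathfrak F_Z$. The two upper bounds follow from
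$$q(V)\le q(Z')+cN^{1/n}$$
and the induction hypothesis. The lower bound in 2 holds because $V$ dominates the curves concerned. ∎

**Corollary 4.2.4.** *Let $X$ be a smooth projective variety of dimension $n$ and Picard number one. There is a constant $c$ such that $b_1(V)\le cN^{1/n}$ for every Galois covering $V\to X$ of degree $N$.*

*Proof.* An admissible fibration is a morphism to a projective variety of dimension strictly between $0$ and $n$. There is no such morphism if the Picard number is one. We apply Proposition 4.2.2 with $D=\emptyset$. ∎

## 5. Applications and examples

Let $f$ be a fibration of a smooth variety $U$. After shrinking the source and the target, $f$ becomes a topologically locally trivial map $U'\to Z$ with connected fibers. Let $\Lambda_f$ be the image in $\pi_1(U)$ of the fundamental group of a fiber. It is finitely generated. It is normal, since $\pi_1(U')\to\pi_1(U)$ is surjective. For a Galois covering $V$ with group $G$, we have
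$$N_f(V)=[G:\text{image of }\Lambda_f].\tag{5.1}$$

### 5.1. Congruence coverings

Let $\mathbf G\subset GL_r$ be a connected, simply connected semisimple group over $\mathbb Q$, almost simple over $\mathbb Q$. Let $M\ge1$ be an integer. We use the strong approximation theorem [We], [No]: a finitely generated Zariski dense subgroup of $\mathbf G(\mathbb Z[1/M])$ has open closure in $\prod_{p\nmid M}\mathbf G(\mathbb Z_p)$.

A representation of $\pi_1(U)$ is called *big* if it has infinite image on every smooth locally closed subvariety of positive dimension through a very general point.

**Theorem 5.1.1.** *Let $U$ be a smooth variety of dimension $n\ge1$, and let $\rho\colon\pi_1(U)\to\mathbf G(\mathbb Z[1/M])$ be a big representation with Zariski dense image. Let $\Pi$ be the closure of the image in $\prod_{p\nmid M}\mathbf G(\mathbb Z_p)$. There is a constant $c$ such that the covering $V$ defined by any open normal subgroup of $\Pi$ of index $N$ satisfies*
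$$q(V)\le cN^{1/n}.$$

*Proof.* Let $f\in\mathfrak F$ be different from the identity. The group $\rho(\Lambda_f)$ is infinite, and it is normalized by a Zariski dense subgroup. Its Zariski closure is thus an infinite normal $\mathbb Q$-subgroup, which must be $\mathbf G$. By strong approximation, the closure of $\rho(\Lambda_f)$ has finite index in $\Pi$. By (5.1), the number $N_f(V)$ is bounded independently of $V$. We conclude by Theorem 4.2.3.1. ∎

Let $\Gamma\subset SU(n,1)$ be a cocompact lattice with $n\ge2$. We recall how its congruence subgroups are defined (cf. [DM, §12]). By local rigidity, the traces of the adjoint representation generate a number field $F$. After passing to a torsion-free subgroup of finite index, we have $\Gamma\subset\mathbf H(F)$ for an $F$-form $\mathbf H$ of $SU(n,1)$.

The group $\Gamma$ is Zariski dense in $\mathbf G={\rm Res}_{F/\mathbb Q}\mathbf H$. Indeed, it is dense in each geometric factor, and distinct embeddings of $F$ differ on the adjoint traces. Since $\Gamma$ is finitely generated, it lies in $\mathbf G(\mathbb Z[1/M])$ for some $M$. Its normal congruence subgroups are the inverse images of the open normal subgroups of $\Pi$.

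**Corollary 5.1.2.** *Whether or not $\Gamma$ is arithmetic, there is a constant $c$ such that*
$$b_1(\Gamma')\le c\,[\Gamma:\Gamma']^{1/n}$$
*for every normal congruence subgroup $\Gamma'$ of $\Gamma$.*

*Proof.* Let $U$ be the quotient of the ball by $\Gamma$. Bounded holomorphic functions on a smooth variety are constant. So no finite covering of a subvariety of positive dimension lifts to the ball. Hence the inclusion $\Gamma\to\mathbf G(\mathbb Z[1/M])$ is big, and Theorem 5.1.1 applies. ∎

### 5.2. Mapping class groups

Let $g\ge3$. We use two known results.

- Every non-constant morphism from $\overline M_g$ to a projective variety is generically finite onto its image [GKM, Corollary 0.10].
- If $\Gamma\subset{\rm Mod}_g$ has finite index, then a power of a Dehn twist lying in $\Gamma$ vanishes in $H_1(\Gamma,\mathbb Q)$ [Pu, Theorem A].

**Theorem 5.2.1.** *There is a constant $c_g$ such that every normal subgroup $\Gamma\subset{\rm Mod}_g$ of finite index satisfies*
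$$b_1(\Gamma)\le c_g\,[{\rm Mod}_g:\Gamma]^{1/(3g-3)}.$$

*Proof.* Let $Y^\circ$ be the quotient of Teichmüller space by $\Gamma$. Let $Y$ be the normalization of $\overline M_g$ in $Y^\circ$, and put $G={\rm Mod}_g/\Gamma$. Then $Y/G=\overline M_g$, and $Y\to\overline M_g$ has degree $|G|$. It is étale over the open subset of smooth curves without automorphisms, which does not depend on $\Gamma$. The variety $\overline M_g$ is $\mathbb Q$-factorial.

In the Kuranishi space of a stable curve, the boundary has normal crossings. So $Y$ has quotient singularities by Abhyankar's lemma. In particular, $Y$ is a rational homology manifold with $b_1(Y)=2q(Y)$, and its Albanese map $Y\to A$ is a morphism.

The map $H_1(\Gamma,\mathbb Q)=H_1(Y^\circ,\mathbb Q)\to H_1(Y,\mathbb Q)$ is surjective. Its kernel is spanned by loops around the boundary divisors. Multiples of these loops are represented by powers of Dehn twists, so the kernel is zero. Hence $b_1(\Gamma)=2\dim A$.

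Take $B\subset A$ as in Corollary 3.2.2, and let $S$ be the image of $Y$ in $A/B$. The group $G$ acts on $S$. The induced morphism $\overline M_g\to S/G$ is not generically finite, so it is constant. Thus $S$ is a point and $A=B$. The bound on $\dim B$ gives the assertion. ∎

**Corollary 5.2.2.** *Let $\rho$ be an irreducible complex representation of ${\rm Mod}_g$ with finite image $G$. Then*
$$\dim\rho\cdot\dim H^1({\rm Mod}_g,\rho)\le c_g\,|G|^{1/(3g-3)}.$$
*In particular, $H^1({\rm Mod}_g,\rho)=0$ if $\dim\rho>c_g|G|^{1/(3g-3)}$.*

*Proof.* By Shapiro's lemma, we have $H^1(\ker\rho,\mathbb C)=H^1({\rm Mod}_g,\mathbb C[G])$. The regular representation contains $\rho$ with multiplicity $\dim\rho$. ∎

### 5.3. Optimality

Let $C$ be a smooth projective curve of genus at least two, and let $U$ be the variety of unordered sets of $n\ge2$ distinct points of $C$. For each alternating group $G$ on at least five letters, choose a Galois covering $C'\to C$ with group $G$. Let $V\subset C'^n$ and $V_1\subset C'\times C^{n-1}$ be the inverse images of $U$.

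Then $V\to U$ is a Galois covering with group $G^n\rtimes\mathfrak S_n$. The covering $V_1\to U$ is an intermediate covering of degree $n!\,|G|$, and it is not Galois.

**Proposition 5.3.1.** *We have $q(V)\ge n|G|$ and $q(V_1)\ge|G|$. For every fibration $f$ of $U$ other than the identity, we have*
$$N_f(V_1)\le N_f(V)\le n!$$
*when $|G|$ is large.*

*Proof.* The genus of $C'$ is at least $|G|$. This gives the first assertion.

A general fiber of $f$ has positive dimension. A component of its inverse image in $C^n$ therefore dominates one of the factors. The fundamental group of this component has image of finite index in $\pi_1(C)$. When $|G|$ exceeds this index, the image of $\Lambda_f$ in $G^n\rtimes\mathfrak S_n$ is non-trivial. It is normal, so it contains the unique minimal normal subgroup $G^n$. The second assertion follows from (5.1). ∎

Since $V$ has degree $n!\,|G|^n$, the exponent $1/n$ in Theorem 4.2.3.1 cannot be lowered for any choice of $\mathfrak F$. The coverings $V_1$ show that the theorem fails without the Galois assumption.
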